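\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Infinite Burnside groups of matrices over division rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
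We show that free Burnside groups of sufficiently large odd exponent $n$ embed in $\GL_n(D)$, where $D$ is a division ring of characteristic zero. This gives a negative answer to the Burnside problem for skew linear groups, even in bounded exponent.
\end{abstract}

\section{Introduction}

The purpose of this paper is to decide whether a finitely generated periodic group of matrices over a division ring has to be finite. We first recall the situation over fields.

\subsection{The classical Burnside--Schur theorem}

A group is \emph{periodic} if each of its elements has finite order, and has \emph{bounded exponent} if these orders have a common multiple. Burnside asked whether a finitely generated periodic group is finite. For linear groups it is.

\begin{theorem}[Burnside--Schur]
\label{classical}
Let $K$ be a field. Every finitely generated periodic subgroup of $\GL_d(K)$ is finite.
\end{theorem}

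Burnside \cite{Bur} proved this for complex groups of bounded exponent, and Schur \cite{Schur} removed the bound. A proof over an arbitrary field is given in \cite{Kap}. Procesi \cite{Pro} extended the theorem to algebras with a polynomial identity, which covers matrices over a division ring of finite dimension over its centre.

For abstract groups the answer is negative. Golod \cite{Gol} found counterexamples of unbounded exponent. Let $F_m$ be the free group of rank $m\geq 2$, and let $B(m,n)=F_m/F_m^n$ be the \emph{free Burnside group} of exponent $n$. Novikov and Adian \cite{NA} proved that $B(m,n)$ is infinite for large odd $n$. For large primes $p$, Ol'shanskii \cite{Ol} constructed \emph{Tarski monsters}: infinite groups in which every proper non-trivial subgroup has order $p$.

\subsection{Skew linear groups}

A \emph{skew linear group} is a subgroup of $\GL_d(D)$ for a division ring $D$. The following question, often attributed to Kaplansky, is one of the basic problems about these groups; we refer to the book \cite{SW} and the survey \cite{HMM} for background.

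\begin{question}
\label{mainquestion}
Let $D$ be a division ring. Is every finitely generated periodic subgroup of $\GL_d(D)$ finite? Is this at least true for subgroups of bounded exponent?
\end{question}

A good deal is known once local finiteness is assumed. Herstein \cite{Her} and Amitsur \cite{Ami} classified the finite subgroups of division rings, and there is a detailed structure theory of locally finite skew linear groups \cite[Chapter 2]{SW}. The parallel question for algebras, Kurosh's problem on algebraic division rings, was recently answered in the negative in \cite{Kur}. That result concerns algebraic elements rather than elements of finite order, and we make no use of it.

Our main theorem answers both parts of Question \ref{mainquestion}.

\begin{theorem}[Theorem \ref{burnsidetheorem}]
Let $m\geq 2$ and let $n$ be a sufficiently large odd integer. There is a division algebra $D$ over $\C$ and an embedding of algebras
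$$\C[B(m,n)]\hookrightarrow M_n(D).$$
In particular, $\GL_n(D)$ contains an infinite $m$-generator group of exponent $n$.
\end{theorem}

For the group algebra, the size $n$ is the smallest possible. The parity condition cannot be dropped, see Proposition \ref{even}. The same proof gives simple examples.

\begin{theorem}[Theorem \ref{tarskitheorem}]
For every sufficiently large prime $p$, there is a division algebra $D$ over $\C$ such that $\GL_p(D)$ contains a Tarski monster of exponent $p$.
\end{theorem}

Our examples have characteristic zero and large degree. We do not settle the versions of Question \ref{mainquestion} in which one requires $d=1$, or requires $D$ to have positive characteristic.

\subsection{Connection to the Atiyah conjecture}

Let $G$ be a group whose finite subgroups have bounded order, and let $d_G$ be the least common multiple of these orders. The strong Atiyah conjecture for $G$ states that every matrix over $\C[G]$ has von Neumann rank in $\frac{1}{d_G}\Z$. Since the work of Linnell \cite{Lin}, statements of this kind have been used to embed group algebras in Artinian rings. The conjecture holds for virtually compact special groups, by Schreve \cite{Schr} and Jaikin-Zapirain \cite{JZ}.

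Very recently, Bunina, Miasnikov and Muliarchyk \cite{BMM} proved that every rank over a hyperbolic group $G$ is the trace of a projection over the reduced $C^*$-algebra $C_r^*(G)$. Their theorem is the main analytic input of this paper. They deduce the strong Atiyah conjecture when $G$ is torsion-free. When $G$ has torsion they obtain a common denominator $N_G$ which depends on $G$, and they explain that traces of projections cannot in general give $N_G=d_G$, because of examples going back to Roy \cite{Roy}.

The group $B(m,n)$ is a direct limit of hyperbolic groups $G(i)$ with $d_{G(i)}=n$. To pass to the limit, we need a denominator that does not depend on $i$. We obtain it from the asphericity of the presentations of the $G(i)$.

\begin{theorem}[Theorem \ref{atiyahtheorem}]
Let $G$ be a hyperbolic group with a finite aspherical presentation
$$\langle x_1,\dots,x_m\mid w_1^{n_1},\dots,w_r^{n_r}\rangle,$$
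where all the $n_j$ are odd. Then $G$ satisfies the strong Atiyah conjecture over $\C$.
\end{theorem}

Let us describe the argument. Such a group has a two-dimensional classifying space for proper actions, in which only vertices have non-trivial stabilisers. Complex conjugation preserves traces, but acts by $-1$ on the $K$-homology of a free $2$-cell. Hence twice any trace is accounted for by the vertex stabilisers, however many relators there are. Each $\C[G(i)]$ then embeds in the $n\times n$ matrices over some division algebra, and we take an ultraproduct.

\medskip
\noindent\textbf{Structure of the paper}

Section \ref{background} collects the results that we quote. In Section \ref{sectionspace}, we construct the classifying space of an aspherical presentation, and in Section \ref{sectiontrace} we use it to bound the denominators of traces. Section \ref{sectiondivision} turns such a bound into a matrix representation over a division algebra. The main theorems are proved in Section \ref{sectionburnside}.

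\medskip
\noindent\textbf{Conventions}

Algebras and their homomorphisms are unital. A division algebra over $\C$ is a division ring containing $\C$ in its centre, with no restriction on the dimension. Hyperbolic means word-hyperbolic. We write $I_t$ for the $t\times t$ identity matrix and $A\oplus B$ for the block diagonal sum of two matrices.

\section{Background}
\label{background}

In this section, $G$ is a countable discrete group.

\subsection{The von Neumann rank}

Our reference is \cite[Chapters 1 and 8]{Lubook}. We have inclusions of $*$-algebras
$$\C[G]\subset C_r^*(G)\subset \cN(G)\subset \cU(G),$$
where $\cN(G)$ is the group von Neumann algebra and $\cU(G)$ is the algebra of operators affiliated to it. Let $\tau$ be the canonical trace on $\cN(G)$, extended to square matrices by summing over the diagonal. It induces a homomorphism $\tau:K_0(C_r^*(G))\to\R$.

The \emph{rank} $\rk A$ of a matrix $A$ over $\cU(G)$ is the trace of the projection onto the closure of its image. It has the following properties:
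\begin{itemize}
\item $\rk 1=1$, and $\rk A>0$ whenever $A\neq 0$;
\item $\rk(A\oplus B)=\rk A+\rk B$;
\item $\rk(PAQ)=\rk A$ if $P$ and $Q$ are invertible;
\item $\rk(e+f)=\rk e+\rk f$ if $e,f$ are idempotents with $ef=fe=0$.
\end{itemize}

Let $x\in\cU(G)$ be self-adjoint. Applying to $x$ the Borel function that sends $t\neq0$ to $t^{-1}$ and $0$ to $0$, we obtain a self-adjoint element $x^\dagger\in\cU(G)$. The element $xx^\dagger=x^\dagger x$ is the projection onto $(\ker x)^\perp$, and
\begin{equation}
\label{dagger}
xx^\dagger x=x,\qquad x^\dagger x x^\dagger=x^\dagger.
\end{equation}

\begin{theorem}[{\cite[Theorem B]{BMM}}]
\label{bmm}
Let $G$ be a hyperbolic group, possibly with torsion, and let $A$ be a matrix over $\C[G]$. There are an integer $k$ and a projection $P\in M_k(C_r^*(G))$ such that $\rk A=\tau(P)$.
\end{theorem}

\subsection{The assembly map}

Let $Z$ be a second countable locally compact space with a proper $G$-action. We abbreviate Kasparov's equivariant $K$-homology in degree zero to
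$$K^G(Z):=KK_0^G(C_0(Z),\C).$$
We use the following standard facts; see \cite{Kas} and \cite{BCH}.

\begin{enumerate}[label=(K\arabic*)]
\item If $Y\subset Z$ is closed and invariant, then $K^G(Y)\to K^G(Z)\to K^G(Z\setminus Y)$ is exact. Finite disjoint unions of $G$-spaces give direct sums.

\item If $H\leq G$ is finite and $V$ is an $H$-space, then restriction is an isomorphism $K^G(G\times_HV)\cong K^H(V)$. In particular, $K^G(G/H)\cong K_0(\C[H])$, while $K^G(G\times\R)=0$ and $K^G(G\times\R^2)\cong\Z$. The last isomorphism is the pairing with the Bott class $\beta\in K_0(C_0(\R^2))$.

\item If $G\backslash Z$ is compact, there is an \emph{assembly map} $\mu_Z:K^G(Z)\to K_0(C_r^*(G))$, natural in $Z$. It is the reduced descent homomorphism followed by the Kasparov product with a projection $p_Z\in C_0(Z)\rtimes_rG$, which is built from a real-valued cut-off function. For $Z=G/H$, its image is that of the induction map $K_0(\C[H])\to K_0(C_r^*(G))$.
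\end{enumerate}

A \emph{model for $\underline{E}G$} is a $G$-CW complex with finite stabilisers in which the fixed set of every finite subgroup is contractible.

\begin{theorem}
\label{assembly}
Let $X$ be a cocompact model for $\underline{E}G$.
\begin{enumerate}[label=\roman*)]
\item \emph{(Mineyev--Yu \cite[Theorem 20]{MY}, using work of Lafforgue \cite{Laf}.)} If $G$ is hyperbolic, then $\mu_X$ is an isomorphism.
\item \emph{(L\"uck \cite{Lutrace}.)} The image of $\tau\circ\mu_X$ lies in the subring of $\mathbb{Q}$ generated by the numbers $1/|H|$, where $H$ runs over the finite subgroups of $G$.
\end{enumerate}
\end{theorem}

\subsection{Aspherical presentations}

Consider a finite presentation
\begin{equation}
\label{presentation}
G=F_m/N=\langle x_1,\dots,x_m\mid w_1^{n_1},\dots,w_r^{n_r}\rangle,
\end{equation}
where the $w_j$ are non-empty cyclically reduced words and $n_j\geq1$. We call the $n_j$ its \emph{exponents}. Let $C_j\leq G$ be the cyclic subgroup generated by the image of $w_j$. Conjugation makes $N/[N,N]$ a $\Z[G]$-module, and $C_j$ fixes the class of $w_j^{n_j}$. We therefore have a surjection
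$$\theta:\bigoplus_{j=1}^r\Z[G/C_j]\to N/[N,N],\qquad gC_j\mapsto g\cdot[w_j^{n_j}].$$

\begin{definition}
\label{aspherical}
The presentation \eqref{presentation} is \emph{aspherical} if $|C_j|=n_j$ for all $j$ and $\theta$ is an isomorphism.
\end{definition}

\begin{definition}
Let $n\geq1$. An \emph{$n$-tower} for a group $\Gamma$ is an increasing sequence $\cR_1\subset\cR_2\subset\cdots$ of finite sets of words in $x_1^{\pm1},\dots,x_m^{\pm1}$ such that:
\begin{enumerate}[label=\roman*)]
\item $\Gamma\cong\langle x_1,\dots,x_m\mid\bigcup_i\cR_i\rangle$;
\item each presentation $G(i)=\langle x_1,\dots,x_m\mid\cR_i\rangle$ is aspherical, with exponents dividing $n$;
\item each $G(i)$ is hyperbolic.
\end{enumerate}
\end{definition}

Ol'shanskii's graded presentations provide such towers.

\begin{theorem}[Ol'shanskii \cite{Ol}]
\label{olshanskii}
There is an integer $n_0$ with the following properties.
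\begin{enumerate}[label=\roman*)]
\item For $m\geq2$ and odd $n\geq n_0$, the group $B(m,n)$ is infinite and has an $n$-tower.
\item For every prime $p\geq n_0$, there is a two-generator Tarski monster of exponent $p$ which has a $p$-tower.
\end{enumerate}
\end{theorem}

Since this statement gathers several results of \cite{Ol}, we indicate where they are found. The set $\cR_i$ consists of the relators of rank at most $i$. The Burnside groups are treated in \S\S18--19 and the Tarski monsters in \S\S25--28. These sections include the orders of the periods and the absence of reduced spherical diagrams over each $G(i)$. The resulting description of the relation module, which is our Definition \ref{aspherical}, is in \S32. Hyperbolicity of the $G(i)$ is a well-known consequence of the Greendlinger-type results of \S16 and \S22; see also \cite{Ol93} and \cite{IO96}.

\section{The classifying space of an aspherical presentation}
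\label{sectionspace}

In this section and the next, $G$ is given by a finite aspherical presentation \eqref{presentation}.

Let $\Lambda$ be the Cayley graph of $G$, with one oriented edge from $g$ to $gx_k$ for each $g\in G$ and each $k$. The left action of $G$ on $\Lambda$ is free. For each $j$, let $\Delta_j$ be a disc whose boundary is divided into edges spelling $w_j^{n_j}$. Since $|C_j|=n_j$, the group $C_j$ acts faithfully on $\Delta_j$ by rotations, with $w_j$ shifting the boundary by one copy of the word $w_j$. The loop in $\Lambda$ that starts at $1$ and spells $w_j^{n_j}$ is then a $C_j$-equivariant map $\partial\Delta_j\to\Lambda$. Attaching discs along the translates of these loops, we obtain
$$X:=\Lambda\cup\bigsqcup_{j=1}^r G\times_{C_j}\Delta_j.$$

We cut each disc into sectors by joining its centre to the vertices of its boundary. This makes $X$ a two-dimensional $G$-CW complex with finitely many orbits of cells. The stabiliser of the centre of a disc is conjugate to some $C_j$, and every other point has trivial stabiliser. In particular, $X$ is locally finite and the action is proper.

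\begin{lemma}
\label{contractible}
The complex $X$ is contractible.
\end{lemma}

\begin{proof}
We have $\pi_1(\Lambda)=N$, and the attaching loops represent the conjugates of the relators. Hence $X$ is simply connected. In the cell structure before subdivision, the boundary map from $2$-chains to $H_1(\Lambda)=N/[N,N]$ is $\theta$. Thus $H_2(X)=\ker\theta=0$, and the claim follows from the theorems of Hurewicz and Whitehead.
\end{proof}

The next proposition is a form of a theorem of Serre and Huebschmann \cite{Hue}. We include a direct proof.

\begin{proposition}
\label{model}
Every non-trivial finite subgroup of $G$ fixes exactly one point of $X$. Consequently, $X$ is a cocompact model for $\underline{E}G$, and every non-trivial finite subgroup of $G$ is conjugate into some $C_j$.
\end{proposition}

\begin{proof}
The fixed set of a non-trivial element consists of centres of discs, so it is discrete. Suppose first that $g$ has prime order $p$. By Lemma \ref{contractible} and Smith theory \cite[VII.10]{Bro}, the fixed set $X^g$ has the mod $p$ homology of a point. It is therefore a single point.

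Next, let $g\neq1$ have any finite order, and choose a power $h$ of $g$ of prime order. As $g$ commutes with $h$, it preserves the one-point set $X^h$. Also $X^g\subset X^h$, so $X^g$ is a single point.

Finally, let $H\neq1$ be finite, and let $\Omega$ be the union of the sets $X^g$ over $g\in H\setminus\{1\}$. This is a finite non-empty $H$-set. If it has $s$ orbits, the orbit-counting formula gives
$$s|H|=|\Omega|+|H|-1.$$
Every point of $\Omega$ has a non-trivial stabiliser in $H$, so $|\Omega|\leq s|H|/2$. It follows that $s|H|/2\leq|H|-1$, whence $s=1$ and $|\Omega|=1$. The only point of $\Omega$ is the only fixed point of $H$.
\end{proof}

\section{Denominators of traces}
\label{sectiontrace}

We keep the notation of Section \ref{sectionspace}, and fix a common multiple $n$ of the exponents $n_j$. Our aim is the following estimate, which involves neither the number nor the lengths of the relators.

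\begin{proposition}
\label{twice}
For every $\xi\in K^G(X)$, we have $2\tau(\mu_X(\xi))\in\frac1n\Z$.
\end{proposition}

\subsection{Complex conjugation}

The proof uses the usual conjugation involution in complex $K$-theory. Replacing a Kasparov cycle by its complex conjugate gives an additive map
$$KK^G(A,B)\to KK^G(\overline A,\overline B),$$
where $\overline A$ is the algebra $A$ with conjugate scalar multiplication. This operation is compatible with $*$-homomorphisms, restriction to subgroups, descent and Kasparov products.

Conjugating the values of functions and the coefficients of group elements identifies each of $C_0(Z)$, $C_0(Z)\rtimes_rG$ and $C_r^*(G)$ with its conjugate algebra. We thus obtain involutions $\xi\mapsto\overline\xi$ on $K^G(Z)$ and on $K_0(C_r^*(G))$. On the latter group, the class of a projection $P$ is sent to the class of the projection $\overline P$ with conjugate coefficients.

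\begin{lemma}
\label{conjugation}
These involutions have the following properties.
\begin{enumerate}[label=\roman*)]
\item They commute with both maps in \emph{(K1)}.
\item If $G\backslash Z$ is compact, then $\tau(\mu_Z(\overline\xi))=\tau(\mu_Z(\xi))$ for all $\xi\in K^G(Z)$.
\item On $K^G(G\times\R^2)$, the involution is multiplication by $-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps in (K1) are induced by restriction of functions and by extension by zero. Both commute with conjugation of functions, which proves i).

The projection $p_Z$ of (K3) is real, so $\mu_Z(\overline\xi)=\overline{\mu_Z(\xi)}$. For a projection $P$ over $C_r^*(G)$, we have $\tau(\overline P)=\overline{\tau(P)}=\tau(P)$. This proves ii).

For iii), the restriction isomorphism in (K2) commutes with conjugation, so we may take $G$ to be trivial. Regard the Bott class as $\beta=[L]-[1]$, where $L$ is a line bundle of degree $\pm1$ on $S^2$. The conjugate bundle has the opposite degree, so $\overline\beta=-\beta$. Conjugation does not change the index of a Fredholm operator, and therefore
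$$\langle\beta,\overline\xi\rangle=\langle\overline\beta,\xi\rangle=-\langle\beta,\xi\rangle.$$
Pairing with $\beta$ is injective, so $\overline\xi=-\xi$.
\end{proof}

\subsection{The strong Atiyah conjecture for odd exponents}

We write $X^0\subset X^1$ for the $0$-skeleton and the $1$-skeleton of $X$.

\begin{proof}[Proof of Proposition \ref{twice}]
The group $G$ permutes the sectors freely, so $X\setminus X^1$ is a finite disjoint union of copies of $G\times\R^2$. By parts i) and iii) of Lemma \ref{conjugation}, the class $\xi+\overline\xi$ maps to zero in $K^G(X\setminus X^1)$. By (K1), it comes from $K^G(X^1)$.

The edges are also permuted freely, so $K^G(X^1\setminus X^0)=0$ by (K2). Hence $K^G(X^0)\to K^G(X^1)$ is surjective, and $\xi+\overline\xi$ is the image of some $\eta\in K^G(X^0)$.

Now $X^0$ is a finite union of orbits $G/H$ with $|H|$ dividing $n$. A projection over $\C[H]$ corresponding to a representation $V$ has trace $\dim V/|H|$. So (K3) gives $\tau(\mu_{X^0}(\eta))\in\frac1n\Z$. By Lemma \ref{conjugation} ii) and the naturality of the assembly map,
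\begin{equation*}
2\tau(\mu_X(\xi))=\tau(\mu_X(\xi+\overline\xi))=\tau(\mu_{X^0}(\eta))\in\tfrac1n\Z.\qedhere
\end{equation*}
\end{proof}

\begin{theorem}
\label{atiyahtheorem}
Let $n$ be odd, and let $G$ be a hyperbolic group with a finite aspherical presentation whose exponents divide $n$. Then
$$\rk A\in\tfrac1n\Z\quad\text{for every matrix $A$ over $\C[G]$.}$$
In particular, $G$ satisfies the strong Atiyah conjecture over $\C$.
\end{theorem}

\begin{proof}
By Theorem \ref{bmm}, the number $\rk A$ is the trace of a class in $K_0(C_r^*(G))$. By Proposition \ref{model} and Theorem \ref{assembly} i), this class is $\mu_X(\xi)$ for some $\xi\in K^G(X)$. Proposition \ref{twice} gives $\rk A\in\frac1{2n}\Z$.

By Proposition \ref{model}, every finite subgroup of $G$ has order dividing $n$. Theorem \ref{assembly} ii) therefore gives $\rk A\in\Z[1/n]$. As $n$ is odd, $\frac1{2n}\Z\cap\Z[1/n]=\frac1n\Z$.

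For the last assertion, take $n$ to be the least common multiple of the exponents. This equals $d_G$, again by Proposition \ref{model}.
\end{proof}

\section{From ranks to division algebras}
\label{sectiondivision}

Here $G$ is any countable group and $n$ any positive integer. We call a subalgebra $S\subset\cU(G)$ \emph{$n$-integral} if every matrix over $S$ has rank in $\frac1n\Z$.

\begin{proposition}
\label{embedding}
If $\C[G]$ is $n$-integral, then it embeds in $M_n(D)$ for some division algebra $D$ over $\C$.
\end{proposition}

This is essentially known, by work of Schofield \cite[Chapter 7]{Scho}, Linnell and Schick \cite{LS}, and Jaikin-Zapirain \cite{JZ}. We give a proof because we need the exact size of the matrices. It rests on the following lemma, which combines Higman's linearisation trick \cite{Hig} with a familiar rank formula for generalised inverses.

\begin{lemma}
\label{adjoin}
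Let $S\subset\cU(G)$ be an $n$-integral $*$-subalgebra, and let $x\in S$ be self-adjoint. Then the algebra $T$ generated by $S$ and $y:=x^\dagger$ is an $n$-integral $*$-subalgebra.
\end{lemma}

\begin{proof}
The algebra $T$ is closed under $*$ because $y$ is self-adjoint. Let $M$ be a matrix over $T$. Write each entry of $M$ as a sum of terms $s_0ys_1\cdots ys_e$ with $s_0,\dots,s_e\in S$, and call $e$ the degree of such a term.

Suppose that some term has degree at least $2$, and split it as a product of two terms of positive degree. This gives $M=M_0+uv$, where $M_0$ is obtained by deleting the term, and the column $u$ and the row $v$ each contain one of the two factors and are zero elsewhere. By row and column operations,
$$\rk\begin{pmatrix}M_0&u\\-v&1\end{pmatrix}=\rk M+1.$$
Replacing $M$ by this larger matrix lowers by one the sum of $e-1$ over all terms of positive degree. After finitely many steps, we may assume that all terms have degree at most $1$. If $t$ of them have degree $1$, then
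$$M=A+B(yI_t)C$$
for some matrices $A,B,C$ over $S$.

By \eqref{dagger}, we have $x^3y^2=y^2x^3=x$ and $y^2x=y$. Writing $x$ and $y$ also for $xI_t$ and $yI_t$, we find
$$
\begin{pmatrix}I&0\\By^2&I\end{pmatrix}
\begin{pmatrix}x^3&xC\\-Bx&A\end{pmatrix}
\begin{pmatrix}I&-y^2C\\0&I\end{pmatrix}
=\begin{pmatrix}x^3&0\\0&M\end{pmatrix}.
$$
The two outer factors on the left are invertible. Hence
$$\rk M=\rk\begin{pmatrix}x^3&xC\\-Bx&A\end{pmatrix}-\rk(x^3I_t).$$
Both matrices on the right have entries in $S$, so $\rk M\in\frac1n\Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{embedding}]
The union of a chain of $n$-integral subalgebras is $n$-integral. By Zorn's lemma, $\C[G]$ lies in a maximal $n$-integral $*$-subalgebra $S\subset\cU(G)$.

Let $a\in S$. By Lemma \ref{adjoin} and maximality, $(a^*a)^\dagger\in S$. The element $(a^*a)^\dagger a^*a$ is the projection onto $(\ker a)^\perp$, so
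$$a\cdot(a^*a)^\dagger a^*\cdot a=a.$$
Thus $S$ is von Neumann regular. Every non-zero idempotent of $S$ has rank at least $1/n$, so a family of non-zero orthogonal idempotents in $S$ has at most $n$ members. A regular ring with no infinite family of this kind is semisimple Artinian \cite[Corollary 2.16]{Goo}. Therefore
$$S\cong M_{d_1}(D_1)\times\dots\times M_{d_s}(D_s)$$
for some division algebras $D_1,\dots,D_s$ over $\C$.

The diagonal matrix units of the $j$-th factor are conjugate in $S$. They therefore have the same rank, say $r_j/n$, where $r_j$ is a positive integer. The diagonal matrix units of all the factors sum to $1$, so
$$r_1d_1+\dots+r_sd_s=n.$$
By Cohn's amalgamation theorem \cite{Cohn}, finitely many division algebras over a field embed in a common one. Choose such a division algebra $D$ for $D_1,\dots,D_s$. The block diagonal map that repeats the $j$-th factor $r_j$ times is an embedding $S\to M_n(D)$, and we restrict it to $\C[G]$.
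\end{proof}

\section{The Burnside problem for skew linear groups}
\label{sectionburnside}

\subsection{Passing to the limit}

The size of the matrices in Proposition \ref{embedding} is constant along a tower. This allows us to apply the standard ultraproduct argument.

\begin{theorem}
\label{towertheorem}
Let $n$ be odd and let $\Gamma$ be a group with an $n$-tower. Then $\C[\Gamma]$ embeds in $M_n(D)$ for some division algebra $D$ over $\C$.
\end{theorem}

\begin{proof}
Write $G(i)=F_m/N_i$ for the groups of the tower, so that $N_1\subset N_2\subset\cdots$ and $\Gamma=F_m/\bigcup_iN_i$. By Theorem \ref{atiyahtheorem} and Proposition \ref{embedding}, there are division algebras $D_i$ over $\C$ and embeddings $\C[G(i)]\to M_n(D_i)$. Let $\varphi_i:\C[F_m]\to M_n(D_i)$ be the composite with the quotient map.

Fix a non-principal ultrafilter $\omega$ on the positive integers. The ultraproduct $D:=\prod_\omega D_i$ is a division algebra over $\C$, and the maps $\varphi_i$ define a homomorphism
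$$\varphi:\C[F_m]\to\prod\nolimits_\omega M_n(D_i)=M_n(D).$$
An element $a\in\C[F_m]$ lies in $\ker\varphi$ exactly when its image in $\C[G(i)]$ is zero for $\omega$-almost all $i$.

The support of $a$ is finite. Hence, for all sufficiently large $i$, two elements of this support have the same image in $G(i)$ if and only if they have the same image in $\Gamma$. For these $i$, the image of $a$ in $\C[G(i)]$ is zero if and only if its image in $\C[\Gamma]$ is zero. It follows that $\ker\varphi$ is the kernel of $\C[F_m]\to\C[\Gamma]$, so $\varphi$ induces the required embedding.
\end{proof}

\begin{remark}
The proof does not compare von Neumann ranks over $\Gamma$ with those over the $G(i)$. In particular, it uses no form of L\"uck approximation, and we make no claim about the Atiyah conjecture for $\Gamma$ itself.
\end{remark}

\subsection{Burnside groups and Tarski monsters}

Let $n_0$ be the constant of Theorem \ref{olshanskii}. We are now in a position to answer Question \ref{mainquestion}.

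\begin{theorem}
\label{burnsidetheorem}
Let $m\geq2$ and let $n\geq n_0$ be odd. Then $\C[B(m,n)]$ embeds in $M_n(D)$ for some division algebra $D$ over $\C$. In particular, $\GL_n(D)$ contains the infinite finitely generated group $B(m,n)$, which has exponent $n$.

If $d<n$, then $\C[B(m,n)]$ does not embed in $M_d(D')$ for any division ring $D'$.
\end{theorem}

\begin{proof}
The first part follows from Theorems \ref{olshanskii} i) and \ref{towertheorem}. For the second, the generator $x_1$ has order exactly $n$, as one sees in the abelianisation. So $\C[B(m,n)]$ contains $\C[\langle x_1\rangle]\cong\C^n$, and hence $n$ non-zero orthogonal idempotents. The ring $M_d(D')$ contains at most $d$ such idempotents.
\end{proof}

\begin{theorem}
\label{tarskitheorem}
Let $p\geq n_0$ be an odd prime. There is a division algebra $D$ over $\C$ such that $\GL_p(D)$ contains an infinite two-generator simple group, all of whose proper non-trivial subgroups have order $p$.
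\end{theorem}

\begin{proof}
Apply Theorem \ref{towertheorem} to the group of Theorem \ref{olshanskii} ii). This group is simple, since a proper non-trivial normal subgroup, together with an element outside it, would generate a subgroup of order $p^2$.
\end{proof}

The embedding also gives information about the group algebras of Burnside groups.

\begin{corollary}
Let $m\geq2$, let $n\geq n_0$ be odd, and let $K$ be a field of characteristic zero. Every nilpotent element $a\in K[B(m,n)]$ satisfies $a^n=0$, and every family of non-zero orthogonal idempotents in $K[B(m,n)]$ has at most $n$ members.
\end{corollary}

\begin{proof}
A counterexample to either statement involves only finitely many coefficients. They generate a subfield of $K$ that embeds in $\C$, so we may assume $K=\C$. Both statements hold in $M_n(D)$, and we conclude by Theorem \ref{burnsidetheorem}.
\end{proof}

We end by observing that Theorem \ref{burnsidetheorem} does not extend to all large exponents.

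\begin{proposition}
\label{even}
Let $m\geq2$, and let $n\geq2^{48}$ be divisible by $2^9$. Then $B(m,n)$ does not embed in $\GL_d(D)$ for any $d$ and any division ring $D$ of characteristic different from $2$.
\end{proposition}

\begin{proof}
For these exponents, $B(m,n)$ contains elementary abelian $2$-groups of every finite rank, by the description of its finite subgroups due to Ivanov and Ol'shanskii \cite{IO97}. On the other hand, commuting involutions in $\GL_d(D)$ can be diagonalised simultaneously, with diagonal entries $\pm1$. So an elementary abelian $2$-subgroup of $\GL_d(D)$ has rank at most $d$.
\end{proof}

\end{document}
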